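\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}\newcommand{\C}{\mathbf C}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\DT}{DT}\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\id}{id}\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\Mod}{Mod}

\begin{document}

\title{Legendrian loops of positive braid knots\\ and the geometry of their complements}
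\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
K\'alm\'an attached a loop of Legendrian knots to each positive braid and found the order of its monodromy $\mu$ for torus braids. We treat every positive braid whose closure is a prime knot $K$. On the augmentation variety, $\mu$ has finite order exactly when $K$ is a torus knot, and it has positive entropy exactly when $S^3\setminus K$ has a hyperbolic piece. For hyperbolic $K$ we compute the entropy from the closed orbits of the pseudo-Anosov flow. For hyperbolic knots and for torus knots we show that $\mu$ generates a subgroup of finite index in the whole cluster modular group. In particular, the cluster modular group of the Grassmannian $\Gr(k,n)$ is finite when $k$ and $n$ are coprime.
\end{abstract}

\section{Introduction}

Our conventions are those of \cite{Ka}. Thus contact homology has $\Z_2$ coefficients, $L_\beta$ is the Legendrian closure of the positive braid word $\beta$, and $\Omega_\beta$ is the loop based at $L_\beta$ that carries the letters of $\beta$, one at a time, from the beginning of the word to its end. Some acquaintance with cluster algebras \cite{Ke2} and Fukaya categories \cite{Se1} will be helpful. The results we need from these subjects are stated where they are used. Throughout, the closure of $\beta$ is a nontrivial prime knot $K$.

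Let $\mu$ be the monodromy of $\Omega_\beta$ on the index $0$ contact homology $H_0(L_\beta)$. It follows from \cite{Ka} that $\mu$ has order $p+q$ for the standard $(p,q)$ torus braid, and that paper leaves the order for other positive braids to future work. Our goal is to show that the answer is dictated by the geometry of the knot complement.

Legendrian loops with monodromy of infinite order were found by Casals and Gao \cite{CG1} and by Casals and Ng \cite{CN}. Gao, Shen, and Weng \cite{GSW} identified $\mu$, up to inversion, with the square of the Donaldson--Thomas transformation $\DT$ of a quiver $Q$ read off from $\beta$. They deduced that $\mu$ has infinite order when $Q$ is acyclic of infinite type. Hughes \cite{Hu} developed an analogy between Legendrian loops and mapping classes, and Galashin and Pylyavskyy \cite{GP} decided the periodicity problem for bipartite recurrent quivers. To our knowledge, none of the following three theorems was known for general $\beta$.

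Let $R$ be the abelianization of $H_0(L_\beta)$, that is, the coordinate ring of the augmentation variety. This variety is rational. In any birational coordinates $\mu^n$ has a degree $d_n$, and changing the coordinates changes $d_n$ by a bounded factor. The limit $\delta=\lim d_n^{1/n}$ is the \emph{dynamical degree} of $\mu$, and $\log\delta$ is its \emph{entropy}. We write $a_n\asymp b_n$ if $a_n/b_n$ is bounded away from $0$ and $\infty$. The knot $K$ is fibered, and we denote the monodromy of its fiber surface $\Sigma$ by $\phi$.

\begin{thm}\label{thm:tri}
\begin{enumerate}[(a)]
\item If $K$ is a torus knot, then $\mu$ has finite order on $R$.
\item If $K$ is not a torus knot but its exterior is a graph manifold, then $d_1+\dots+d_n\asymp n^2$. In particular, $\mu$ has infinite order and zero entropy.
\item If the exterior of $K$ has a hyperbolic JSJ piece, then $\delta\ge\lambda>1$, where $\lambda$ is the largest dilatation of a pseudo-Anosov component of $\phi$.
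\end{enumerate}
\end{thm}

When $K$ is hyperbolic, $\phi$ is freely isotopic to a pseudo-Anosov map. Each of its periodic orbits $\gamma$ that avoids the singular points has an integer \emph{index} (Definition \ref{def:ind}). This is twice the period plus the number of half-turns that the invariant foliations make along $\gamma$.

\begin{thm}\label{thm:entropy}
Let $K$ be hyperbolic. Then all these orbits have positive index, and
\[\log\delta=2\lim_{n\to\infty}\frac1n\log\#\{\,\gamma\mid\ind\gamma\le n\,\}.\]
Moreover, $\delta$ is an algebraic integer.
\end{thm}

Other loops can be built from conjugations and braid moves, as in \cite{CG1,GSW}. Their monodromies lie in the cluster modular group $G(Q)$. This group has been determined for acyclic quivers \cite{ASS} and for quivers of finite mutation type, but the quiver of a typical braid is of neither kind.

\begin{thm}\label{thm:index}
If $K$ is hyperbolic or a torus knot, then $\DT$ generates a subgroup of finite index in $G(Q)$. Hence every loop built from conjugations and braid moves has a nonzero power whose monodromy on $R$ is a power of $\mu$.
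\end{thm}

Let $\mathscr L$ and $\mathscr K$ be the Legendrian and the smooth knot type of $L_\beta$, viewed as spaces of knots.

\begin{cor}\label{cor:kernel}
If $K$ is not a torus knot, then $[\Omega_\beta]^2$ generates an infinite cyclic subgroup of the kernel of $\pi_1(\mathscr L)\to\pi_1(\mathscr K)$, and this subgroup acts faithfully on $H_0(L_\beta)$.
\end{cor}

\begin{cor}\label{cor:grass}
If $k$ and $n$ are coprime and $2\le k\le n-2$, then the cluster modular group of $\Gr(k,n)$ is finite.
\end{cor}

Fraser \cite{Fr} conjectured generators for the cluster modular groups of Grassmannians. Corollary \ref{cor:grass} confirms the coprime case of his conjecture up to finite index. We do not determine that index, and we do not treat links of several components.

Here is an outline. Section \ref{sec:cluster} recalls how $\mu$ acts in cluster coordinates. In section \ref{sec:surface} we draw $Q$ on $\Sigma$, and in section \ref{sec:algebra} we extract from the drawing an algebra $A$ of global dimension at most two. The degrees of the powers of $\mu$ are measured by the Serre functor of $A$, which in turn lifts $\phi$. In section \ref{sec:count} we combine these facts with a nilpotence lemma and show that $d_n$ is comparable to a graded count of intersection points of curves on $\Sigma$. The last three sections derive the three theorems from this comparison.

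Several ingredients are borrowed. The relation between Serre functors and monodromy is due to Kontsevich and Seidel \cite{Se1,Se2}. Keller \cite{Ke3} used Serre functors to prove periodicity of cluster transformations. The growth of Floer homology under pseudo-Anosov maps was read as an entropy in \cite{DHKK}. The polygons of section \ref{sec:surface} appear in \cite{CG2}, and our weights on the arrows follow \cite{ART}.

\section{Monodromy maps in cluster coordinates}\label{sec:cluster}

Let $\beta$ have $q$ strands. The occurrences of $\sigma_i$ in the word form its $i$'th \emph{row}, and a pair of consecutive occurrences is a \emph{brick}.

\begin{Def}
The vertices of the quiver $Q$ are the bricks. A \emph{horizontal} arrow leads from each brick to the next brick in its row. If two bricks lie in adjacent rows and their letters alternate in the word, then a \emph{slanted} arrow leads from the later brick to the earlier one.
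\end{Def}

Fix two adjacent rows, delete all other letters, and let $U_1,\dots,U_s$ be the maximal runs of equal letters in what remains. For $1<j<s$, let $b_j$ be the brick that reaches from the last letter of $U_{j-1}$ to the first letter of $U_{j+1}$. The slanted arrows between the two rows are the arrows $b_{j+1}\to b_j$. For $2<j<s-1$ we have the chordless oriented cycle
\[F_j\colon\quad b_{j+1}\to b_j\to b_{j-1}\to\cdots\to b_{j+1},\]
whose unnamed arrows are horizontal. These cycles are the \emph{faces} of $Q$.

\begin{lemma}\label{lem:contr}
The quiver $Q$ is connected. Attaching a $2$-cell along each face results in a contractible complex.
\end{lemma}

\begin{proof}
If no arrow joins rows $i$ and $i+1$, then $s\le3$. After a cyclic permutation and some commutations, $\beta$ is then a word in $\sigma_1,\dots,\sigma_i$ followed by a word in the other generators. This exhibits $K$ as a connected sum, and a summand whose word contains a brick has positive genus. As $K$ is prime, all bricks belong to one summand. So the rows that contain bricks are consecutive, and any two adjacent ones are joined. The slanted arrows and faces between two such rows form a disc or a single edge, which meets each of the two rows in an interval or a point.
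\end{proof}

The slanted arrows between two rows alternate in direction. We give the \emph{weight} $w=0$ to those that go to the same row as the last one, $b_{s-1}\to b_{s-2}$, and the weight $w=1$ to the others. Horizontal arrows have weight $0$. We number the bricks $1,\dots,m$, row by row and from left to right within each row. The rows are taken in an order for which arrows of weight $0$ increase the number. Arrows of weight $1$ then decrease it.

\begin{lemma}\label{lem:faces}
The oriented cycles of weight $1$ are exactly the faces.
\end{lemma}

\begin{proof}
A cycle that passes between two rows does so in both directions. So a cycle of weight $1$ has exactly two slanted arrows, $b_{j+1}\to b_j$ and $b_{l+1}\to b_l$, with $l-j$ odd. The horizontal paths from $b_j$ to $b_{l+1}$ and from $b_l$ to $b_{j+1}$ exist only if $|l-j|\le1$.
\end{proof}

Let $x_1,\dots,x_m$ be the initial cluster variables of $Q$, without coefficients. The \emph{cluster modular group} $G(Q)$ consists of the automorphisms of $\Q(x_1,\dots,x_m)$ that carry the initial seed to a seed with the same quiver. If $Q$ has a maximal green sequence, then $G(Q)$ contains the element $\DT$, which sends $x_b$ to the cluster variable whose $g$-vector is minus the $b$'th basis vector.

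\begin{thm}[Shen--Weng \cite{SW}, Gao--Shen--Weng \cite{GSW}]\label{thm:gsw}
The quiver $Q$ has a maximal green sequence. The field of fractions of $R$ can be identified with $\Z_2(x_1,\dots,x_m)$ so that the monodromy of any loop built from conjugations and braid moves is the reduction of an element of $G(Q)$. In particular, $\mu$ is the reduction of $\DT^2$ or of $\DT^{-2}$.
\end{thm}

In \cite{GSW} there is a marked point at each right cusp, and the augmentation variety is an open subset of an affine space. We have set the corresponding frozen variables equal to $1$. Since $K$ is a knot, the torus that rescales the strands acts simply transitively on the values of the frozen variables. Therefore the open subset is the product of $\operatorname{Spec}R$ and a torus, and $R$ is indeed a domain.

\section{Fiber surfaces of positive braids}\label{sec:surface}

The surface $\Sigma$ has a disc for each strand and a band for each letter. We draw each disc as an upper half-plane completed by a point at infinity, with the bands attached along the real axis in the order of the word. This orients $\Sigma$.

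A brick $b$ in row $i$ gives a simple closed curve $V_b$, which runs through the two bands of $b$ and along a semicircle in each of the discs $i$ and $i+1$. The curves of consecutive bricks cross once, in their common band. The curves of bricks joined by a slanted arrow cross once, in their common disc. There are no other crossings, so the crossings are the arrows of $Q$. The face $F_j$ is visible as the polygon under the semicircle of $b_j$ and above the semicircles of the other row. Its sides follow one another counterclockwise in the direction of the arrows.

The $V_b$ form a basis of $H_1(\Sigma)$. With suitable orientations, their intersection matrix is the exchange matrix $B$ of $Q$. As $\partial\Sigma$ is connected, $\det B=1$.

\begin{lemma}\label{lem:poly}
The faces are the only immersed polygons in $\Sigma$ with convex corners and sides on the curves $V_b$.
\end{lemma}

\begin{proof}
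At each crossing, two opposite quadrants belong to complementary regions that meet $\partial\Sigma$. For a crossing in a band these are the quadrants facing the sides of the band. For a crossing in a disc they are the quadrant under both semicircles and the quadrant above both. A polygon covers no such region. So it cannot cover two adjacent quadrants at any crossing, and it consists of a single complementary region. The regions that miss $\partial\Sigma$ are the faces.
\end{proof}

\begin{lemma}\label{lem:fill}
A connected system of curves whose classes span $H_1(\Sigma;\Q)$ fills $\Sigma$. In particular, the $V_b$ fill $\Sigma$.
\end{lemma}

\begin{proof}
A regular neighborhood of the system is connected and has the same genus as $\Sigma$. So each complementary component is planar and is attached to it along a single circle. It is a disc or a collar of $\partial\Sigma$.
\end{proof}

Let $\tau_b$ be the right-handed Dehn twist along $V_b$. The following is a form of the known description of the monodromy \cite{BLL}. We check it because the order of the factors matters to us.

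\begin{lemma}\label{lem:mono}
Up to conjugation, $\phi=\tau_1\circ\tau_2\circ\cdots\circ\tau_m$.
\end{lemma}

\begin{proof}
The surface $\Sigma$ is the Murasugi sum of the surfaces formed by two adjacent discs and the bands between them. Its monodromy is the product of theirs \cite{St}. Factors from non-adjacent rows commute, so the order of the rows affects the product only by conjugation.

It remains to consider one row with $r$ bands. Let its curves be $V_1,\dots,V_{r-1}$, and let $V_r$ be the curve through the last and the first band. The surface is a plumbing of positive Hopf bands in which all consecutive pairs are plumbed alike. So its monodromy is $\tau_1\cdots\tau_{r-1}$ or $\tau_{r-1}\cdots\tau_1$, and we may assume $r\ge3$. The monodromy commutes with the symmetry that permutes the bands cyclically.

The curves $V_1,\dots,V_r$ bound a polygon in each disc, in counterclockwise order. The twist $\tau_j$ takes $V_{j+1}$ to the resolution of $V_j\cup V_{j+1}$ that rounds off the corner of this polygon. It follows that $\tau_1\cdots\tau_{r-1}$ permutes $V_1,\dots,V_r$ cyclically. The other product takes $V_2$ to $V_1$, but it takes $V_1$ to the opposite resolution of the chain, which is not homologous to $\pm V_r$. So it does not commute with the symmetry.
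\end{proof}

Up to homotopy there is a unique line field $\eta$ on $\Sigma$ for which every $V_b$ has winding number zero. A \emph{grading} of a curve is a continuous real lift $\theta$ of the angle from $\eta$ to its tangent line, measured in half-turns. A crossing of graded curves $C_0$ and $C_1$ has \emph{degree} $\lfloor\theta_1-\theta_0\rfloor+1$ as a morphism from $C_0$ to $C_1$. The curve $C[1]$ is $C$ with $\theta$ lowered by $1$. Each $\tau_b$ preserves $\eta$ up to a homotopy supported near $V_b$, so $\phi$ acts on graded curves.

\begin{lemma}\label{lem:grade}
The $V_b$ can be graded so that each arrow $a\colon b\to b'$ has degree $1-2w(a)$ as a morphism from $V_b$ to $V_{b'}$.
\end{lemma}

\begin{proof}
Choose any gradings. Around a polygon with $r$ corners the degrees add up to $r-2$, and so do the numbers $1-2w(a)$. By Lemma \ref{lem:contr} the difference is a coboundary, which is removed by shifting the gradings.
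\end{proof}

\section{An algebra of global dimension two}\label{sec:algebra}

In this section and the next, all categories are linear over $\C$. Let $\cF$ be the derived wrapped Fukaya category of $(\Sigma,\eta)$. Graded simple closed curves with local systems of rank one are objects of $\cF$. For two non-isotopic curves in minimal position, the crossings form a basis of the morphism space. For isotopic curves this space has dimension at most $2$. Let $\cB$ be the full $A_\infty$-subcategory on $V_1,\dots,V_m$, with nontrivial spin structures. Let $\cA\subset\cB$ be the directed subcategory, which keeps the identities and the morphisms from $V_b$ to $V_{b'}$ for $b<b'$.

By Lemma \ref{lem:grade}, $\cA$ has a morphism of degree $1$ for each arrow of weight $0$, and a morphism $u^*$ of degree $2$, in the opposite direction, for each arrow $u$ of weight $1$. By Lemma \ref{lem:poly}, its only nontrivial products are the following: the weight $0$ arrows of a face multiply to $\pm u^*$, where $u$ is the remaining arrow of that face. Let $W=\sum\pm F$ be the sum of the faces with these signs. By Lemma \ref{lem:contr}, the coefficients of the faces can be given any nonzero values by rescaling the arrows.

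\begin{Def}
The algebra $A$ is the path algebra of the arrows of weight $0$, modulo the cyclic derivatives $\partial_uW$ along the arrows $u$ of weight $1$. Let $\cD=D^b(A)$. Let $E_b$ be the simple module at $b$, and put $E=\bigoplus E_b$.
\end{Def}

\begin{prop}\label{pro:gldim}
The algebra $A$ has global dimension at most $2$. The category $\cD$ is equivalent to the category of twisted complexes over $\cA$, with $E_b$ corresponding to $V_b$.
\end{prop}

\begin{proof}
By Koszul duality, the twisted complexes over $\cA$ form the perfect derived category of a dg algebra $\tilde A$, and the $V_b$ correspond to its simple modules. This is the path algebra on the arrows of weight $0$, in degree $0$, and on further arrows $r_u$, in degree $-1$, with $dr_u=\partial_uW$. It suffices to show that the homology of $\tilde A$ is concentrated in degree $0$.

Let $u\colon b_{j+1}\to b_j$ have weight $1$. It is not the last arrow between its two rows, so it lies on the face $F_{j+1}$. Thus $\partial_uW$ contains the path $p_u$ that goes horizontally from $b_j$ to $b_{j+2}$ and then along $b_{j+2}\to b_{j+1}$. The other term of $\partial_uW$, if there is one, begins with a slanted arrow. So $p_u$ is the leading term in a lexicographic order in which horizontal arrows are the greatest.

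Each $p_u$ has exactly one slanted arrow, namely its last, and this arrow determines $u$. Hence two occurrences of such paths in a longer path never overlap. Filter $\tilde A$ by the lexicographic order, counting $r_u$ as $p_u$. The associated graded complex is a direct sum over the paths of weight $0$. The summand of a path is a tensor product with one acyclic two-term factor for each occurrence of some $p_u$. So there is homology only in degree $0$.
\end{proof}

Let $S$ be the Serre functor of $\cD$, and put $\Theta=S^{-1}[2]$. We now collect what we need about categorification.

The potential $W$ is nondegenerate by \cite{CG2}. Since $Q$ has a maximal green sequence, the Jacobian algebra $\Jac(Q,W)$ is finite dimensional \cite{BDP}. By \cite{Am,Ke1}, there is then a Hom-finite $2$-Calabi--Yau triangulated category $\cC$ and an exact functor $\pi\colon\cD\to\cC$ with $\pi\Theta\cong\pi$ and
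\begin{equation}\label{eq:orbit}
\Hom_\cC(\pi X,\pi Y)=\bigoplus_{k\in\Z}\Hom_\cD(X,\Theta^kY).
\end{equation}
The object $T=\pi A=\bigoplus T_b$ is cluster-tilting. Its endomorphism algebra is $\Jac(Q,W)$, and the grading by $k$ is the grading by weight.

The seeds of $Q$ correspond to the cluster-tilting objects reachable from $T$ by mutations, with $T_b$ corresponding to $x_b$. If $Y$ is an indecomposable summand of such an object and $M=\Hom_\cC(T,Y[1])$, then the cluster variable of $Y$ is
\begin{equation}\label{eq:char}
x^{\mathbf g}\sum_{\mathbf e}\chi\big(\Gr_{\mathbf e}(M)\big)\,x^{B\mathbf e}.
\end{equation}
Here $\Gr_{\mathbf e}(M)$ is the variety of submodules with dimension vector $\mathbf e$, and $\mathbf g$ is the $g$-vector. The vector $\mathbf g$ determines $Y$, and it is read off from a minimal presentation of $M$, so that $|\mathbf g|=O(1+\dim M)$. The object $T_b[1]$ has minus the $b$'th basis vector as its $g$-vector. For all this see \cite{Pa,DK,Ke2}.

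For $\alpha\in G(Q)$, let $T^\alpha$ be the corresponding cluster-tilting object, and put
\[\|\alpha\|=1+\dim\Hom_\cC(T,T^\alpha[1]).\]
Since the shift is an autoequivalence, $T^{\DT^n\alpha}=T^\alpha[n]$.

\begin{lemma}\label{lem:deg}
The degree of the reduction of $\alpha$ modulo $2$ is comparable to $\|\alpha\|$, uniformly in $\alpha$. Only finitely many $\alpha$ have $\|\alpha\|$ below any given bound.
\end{lemma}

\begin{proof}
All exponents in \eqref{eq:char} are $O(1+\dim M)$. As $B$ is invertible, different vectors $\mathbf e$ give different monomials. The zero submodule and $M$ itself contribute monomials with coefficient $1$, and their exponents differ by a vector of size comparable to $\dim M$. This proves the first claim. A bound on $\|\alpha\|$ bounds the $g$-vectors of the summands of $T^\alpha$, which proves the second.
\end{proof}

\begin{lemma}\label{lem:range}
There is a constant $c$ with the following property. Suppose that $\Hom^{-n}(E,\Theta^kE)\ne0$. If $k\ge0$, then $k/c-c\le n\le2k+c$. If $k<0$, then $n\le c$.
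\end{lemma}

\begin{proof}
By Proposition \ref{pro:gldim}, $\Theta$ takes a module to a complex with cohomology in degrees $[-2,0]$, and $\Theta^{-1}$ takes it to one with cohomology in degrees $[0,2]$. As $\Jac(Q,W)$ is finite dimensional, $H^0(\Theta^NA)=0$ for some $N>0$. So $\Theta^N$ takes $\cD^{\le0}$ into $\cD^{\le-1}$. Finally, $E$ has a projective resolution of length at most $2$.
\end{proof}

\section{\boldmath $d_n$ counts intersection points}\label{sec:count}

The inclusion $\cA\subset\cB$ induces an exact functor $\rho\colon\cD\to\cF$ with $\rho E_b=V_b$. We put $V=\bigoplus V_b$.

\begin{prop}[Seidel]\label{pro:seidel}
There is a natural transformation $t\colon\Theta^{-1}\to\id$ and, for $X,Y\in\cD$, a long exact sequence
\begin{multline}\label{eq:les}
\cdots\to\Hom^j(X,\Theta^{-1}Y)\xrightarrow{\,t\,}\Hom^j(X,Y)\to\Hom^j(\rho X,\rho Y)\\
\to\Hom^{j+1}(X,\Theta^{-1}Y)\to\cdots.
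\end{multline}
If $\rho Y$ is a graded simple closed curve $C$, then $\rho\Theta^kY\cong\phi^{-k}C[2k]$ for all $k\in\Z$.
\end{prop}

\begin{proof}
We recall how this follows from \cite{Se1,Se2}. Restriction of Yoneda modules to $\cA$ is a right adjoint $\rho^R$ of $\rho$. Poincar\'e duality in Floer theory identifies the $\cA$-bimodule $\cB/\cA$ with $\cA^\vee[-1]$, which represents $S[-1]$. This gives an exact triangle of functors
\[S[-2]\xrightarrow{\,t\,}\id\to\rho^R\rho\to S[-1],\]
and hence \eqref{eq:les}.

Let $\Phi$ be the composition of the twist functors of $V_1,\dots,V_m$. Expanding the iterated cone produces the bar complex of $\cA$, so $\Phi$ is the cone of the counit $\rho\rho^R\to\id$. The composition $\rho\to\rho\rho^R\rho\to\rho$ is the identity. Therefore $\Phi\rho$ is the cone of $\rho\to\rho\rho^R\rho$ shifted by $[1]$, that is, $\Phi\rho\cong\rho S$. On curves, the twist functor of $V_b$ acts as the graded Dehn twist $\tau_b$. Now apply Lemma \ref{lem:mono}.
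\end{proof}

The sequence \eqref{eq:les} bounds morphisms in $\cF$ by morphisms in $\cD$. The next lemma gives a bound in the other direction.

\begin{lemma}\label{lem:nil}
There is an $N$ such that for all $Y\in\cD$ and all $j$,
\[\dim\Hom^j(E,Y)\le\sum_{i=0}^{N-1}\dim\Hom^j(V,\rho\Theta^{-i}Y).\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:range} we can choose $N$ with $\Hom^0(E,\Theta^NE)=0$. The $N$-fold composite of $t$ can be viewed as a natural transformation $\id\to\Theta^N$, and it vanishes on $E$. Write $H_i=\Hom^j(E,\Theta^{-i}Y)$. By naturality, the composite $H_N\to\cdots\to H_1\to H_0$ of the maps induced by $t$ is zero. Filter $H_0$ by the images of the $H_i$. The $i$'th graded piece is a quotient of the cokernel of $H_{i+1}\to H_i$. By \eqref{eq:les}, this cokernel embeds in $\Hom^j(V,\rho\Theta^{-i}Y)$.
\end{proof}

\begin{Def}
Let $f(n,k)=\dim\Hom^{-n}_\cF(V,\phi^{-k}V[2k])$ and $f(n)=\sum_{k\in\Z}f(n,k)$.
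\end{Def}

By \eqref{eq:les}, the restrictions of Lemma \ref{lem:range} also hold, with a larger $c$, whenever $f(n,k)\ne0$.

\begin{thm}\label{thm:count}
For $n\ge0$ we have $\|\DT^{\pm n}\|\asymp1+f(n)\asymp1+f(n+1)$. Consequently,
\[d_n\asymp1+f(2n).\]
\end{thm}

\begin{proof}
Put $h(n)=\dim\Hom_\cC(T,T[-n])$. Then $\|\DT^{-n}\|=1+h(n-1)$. The Calabi--Yau property shows that $\|\DT^n\|$ has the same value. Degrees of birational maps are submultiplicative, so Lemma \ref{lem:deg} gives
\begin{equation}\label{eq:window}
1+h(n\pm1)\asymp1+h(n).
\end{equation}

Next put $e(n)=\dim\Hom_\cC(\pi E,\pi E[-n])$. As $A$ is an iterated extension of simple modules, $h(n)=O(e(n))$. As $E$ has a projective resolution of length at most $2$, we have $e(n)=O\big(\sum_{|j|\le2}h(n+j)\big)$.

Finally, apply \eqref{eq:les} with $X=E$ and $Y=\Theta^kE$, apply Lemma \ref{lem:nil} with the same $Y$, and sum over $k$. By \eqref{eq:orbit}, this yields
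\[f(n)\le e(n)+e(n-1)\quad\text{and}\quad e(n)\le Nf(n).\]
Together with \eqref{eq:window}, these inequalities give $1+f(n)\asymp1+h(n)$. The statement about $d_n$ follows from Theorem \ref{thm:gsw} and Lemma \ref{lem:deg}.
\end{proof}

\section{\boldmath $\mu$ has finite order only for torus knots}

\begin{proof}[Proof of Theorem \ref{thm:tri}]
Let $I_k=\sum_nf(n,k)$. Up to a bounded error, this is the sum of the geometric intersection numbers $i(V_b,\phi^{-k}V_{b'})$. By the restrictions on the support of $f(n,k)$, there is a constant $c$ such that
\begin{equation}\label{eq:sandwich}
\sum_{0\le k\le n/2-c}I_k-c\ \le\ \sum_{j=0}^nf(j)\ \le\ \sum_{0\le k\le cn+c}I_k+c.
\end{equation}
The curves $V_b$ fill $\Sigma$. So the growth of $I_k$ is given by the Nielsen--Thurston type of $\phi$, viewed as a mapping class of the punctured surface $\mathring\Sigma=\Sigma\setminus\partial\Sigma$ \cite{FLP,Iv}. This type corresponds to the geometric decomposition of the knot exterior \cite{Th}.

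(a) If $K$ is a torus knot, then $\phi$ is periodic and $I_k$ is bounded. By \eqref{eq:sandwich} and Theorem \ref{thm:count}, the numbers $\|\DT^n\|$ have bounded averages. So infinitely many of them lie below a common bound. By Lemma \ref{lem:deg}, two different powers of $\DT$ coincide. Thus $\DT$ has finite order in $G(Q)$, and so does $\mu$ on the domain $R$.

(b) Here some power of $\phi$ is a nontrivial product of Dehn twists along disjoint non-peripheral curves. Hence $1+I_k\asymp1+k$. Both sides of \eqref{eq:sandwich} are then comparable to $n^2$ for large $n$, and the claim follows from Theorem \ref{thm:count}.

(c) Here $I_k^{1/k}\to\lambda$. The left inequality in \eqref{eq:sandwich} gives $\limsup f(n)^{1/n}\ge\lambda^{1/2}$, so $\delta\ge\lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kernel}]
As a loop of smooth knots, $\Omega_\beta$ is the rotation of the closed braid about its axis through $2\pi$. Its square is contractible because $\pi_1(SO(3))=\Z_2$. By Theorem \ref{thm:tri}, $\mu$ has infinite order on the quotient $R$ of $H_0(L_\beta)$.
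\end{proof}

\begin{rem}
The number $p+q$ of \cite{Ka} can be seen on $\Sigma$. For the $(p,q)$ torus knot, $\phi^{pq}$ is the twist along the boundary, which acts on graded curves as $[2(pq-p-q)]$. So $\phi^{-pq}[2pq]$, the effect of $\Theta^{pq}$ on curves, is the shift $[2(p+q)]$. In $\cC$ the functor $\Theta$ becomes the identity, while $[2]$ becomes $\mu^{\pm1}$.
\end{rem}

\section{\boldmath $\delta$ counts closed orbits}

Let $K$ be hyperbolic, and let $\varphi$ be the pseudo-Anosov map of $\mathring\Sigma$ that is isotopic to $\phi$. It is affine for a singular flat metric in which the unstable and stable foliations are horizontal and vertical. We count the puncture among the singular points. The action of $\phi$ on gradings passes to $\varphi$ along the isotopy.

\begin{Def}\label{def:ind}
Let $\gamma$ be a nonsingular periodic orbit of period $k$. The map $\varphi^k$ preserves the horizontal line at a point of $\gamma$ and raises its grading by an integer $r$. The \emph{index} of $\gamma$ is $\ind\gamma=2k+r$.
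\end{Def}

Choose a Markov partition for $\varphi$ whose rectangles $\Pi_i$ have their sides on singular leaves \cite{FLP}. Its transition graph has an edge from $i$ to $j$ for each component of $\varphi(\mathring\Pi_i)\cap\mathring\Pi_j$, and it is strongly connected. Grade the horizontal foliation in the interior of each rectangle. Along each edge $e$, the map $\varphi$ raises this grading by an integer $r(e)$. Put $\ind e=2+r(e)$, and extend this additively to paths. With finitely many exceptions, the primitive cycles of the graph correspond bijectively to the nonsingular periodic orbits, and the correspondence preserves the index.

\begin{lemma}\label{lem:markov}
There is a constant $c$ with the following properties.
\begin{enumerate}[(a)]
\item For each $k\ge1$, all but at most $c$ of the crossings counted by $I_k$ can be assigned a path $p$ of length $k$. The assignment is at most $c$-to-one, and the degree of the crossing, as a morphism from $V$ to $\phi^{-k}V[2k]$, is within $c$ of $-\ind p$.
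\item Every path can be extended, by at most $c$ edges at its ends, to a path that is assigned to some crossing.
\end{enumerate}
\end{lemma}

\begin{proof}
Represent each $V_b$ by a flat geodesic that is a concatenation of saddle connections. None of these is horizontal or vertical. The geodesic $\varphi^{-k}V_b$ has the same number of saddle connections, and its angles at the singular points stay bounded. Transverse crossings of $V$ and $\varphi^{-k}V$ at regular points are essential. All other essential crossings arise at singular points or along common saddle connections, so their number is bounded independently of $k$.

To a transverse crossing $x$ at a regular point, assign an itinerary $p$ of $x,\varphi x,\dots,\varphi^kx$. The points with itinerary $p$ form a subrectangle $\Pi_p$ of the first rectangle of $p$, and $\varphi^k$ maps it affinely into the last rectangle. Both $V$ and $\varphi^{-k}V$ meet $\Pi_p$ in a bounded number of straight segments, so they cross there a bounded number of times.

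There are finitely many segments of $V$ in the rectangles. So their gradings differ from the horizontal gradings by a bounded amount. Every power of $\varphi$ changes the angle between a line and the horizontal by less than a half-turn. Hence the grading of $\varphi^{-k}V[2k]$ at $x$ is that of the first rectangle minus $\ind p$, up to a bounded error. This proves (a).

For (b), fix a path $p_0$ so that a segment of $V$ joins the two vertical sides of the thin vertical strip $\Pi_{p_0}$. Similarly, fix a path $p_1$, of length $l$, so that a segment of $V$ joins the two horizontal sides of the thin horizontal strip $\varphi^l\Pi_{p_1}$. We may take these segments to avoid the singular points. Any path extends by a bounded number of edges to a path $p$, of some length $k$, that begins with $p_0$ and ends with $p_1$. Then $V$ joins the vertical sides of $\Pi_p$ and $\varphi^{-k}V$ joins its horizontal sides. Taking the segments to avoid the corners of the strips as well, we get a transverse crossing in the interior of $\Pi_p$.
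\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
By Lemma \ref{lem:markov} and the restrictions on the support of $f(n,k)$, there is a constant $c$ such that every path of length $k$ has index at least $k/c-c$. Applying this to the powers of a cycle, we see that every cycle has positive index. Also, the number $\nu(n)$ of paths of index at most $n$ is finite. After enlarging $c$, the lemma gives
\[\frac{\nu(n-c)}c-c\ \le\ \sum_{j=0}^nf(j)\ \le\ c\,\nu(n+c)+cn+c.\]
By Theorem \ref{thm:count}, it follows that $\nu(n)^{1/n}\to\delta^{1/2}$.

Every path extends to a closed one by a bounded number of edges. A primitive cycle accounts for only $O(n^2)$ closed paths of index at most $n$. So the primitive cycles have the same exponential growth rate as the paths, which is the formula in the theorem.

Let $\mathsf M(x)$ be the matrix whose $(i,j)$ entry is the sum of $x^{\ind e}$ over the edges from $i$ to $j$. The series $\sum_px^{\ind p}$ is the sum of the entries of $\sum_k\mathsf M(x)^k$. By the Perron--Frobenius theorem, its radius of convergence $\delta^{-1/2}$ is a zero of $\det(1-\mathsf M(x))$. Since all cycles have positive index, this determinant is an integer polynomial with constant term $1$. Thus $\delta^{1/2}$ is an algebraic integer.
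\end{proof}

\begin{exa}
Suppose that $K$ is hyperbolic and $Q$ is a tree. Then $A$ is hereditary of infinite type, and $\Theta^kA$ is concentrated in degree $-k$. Hence $\delta=\lambda^2$. For $\beta=\sigma_1^7\sigma_2\sigma_1^3\sigma_2$, whose closure is the $(-2,3,7)$ pretzel knot, $\delta$ is the square of Lehmer's number.
\end{exa}

\section{\boldmath $\langle\DT\rangle$ has finite index in $G(Q)$}

We first lift the elements of $G(Q)$ to $\cD$. Two results of Amiot and Oppermann \cite{AO} are needed.

The first says that mutation can be carried out with gradings. If a sequence of mutations takes $(Q,W)$ to $(Q',W')$, then there is a grading $w'$ of the arrows of $Q'$ for which $W'$ may be taken homogeneous of degree $1$. Furthermore, the corresponding cluster-tilting object is $\pi X$ for some $X\in\cD$, and $\bigoplus_k\Hom(X,\Theta^kX)\cong\Jac(Q',W')$ as graded algebras.

The second is their recognition theorem. It implies that if this graded algebra is isomorphic to $\bigoplus_k\Hom(A,\Theta^kA)$, then there is an exact autoequivalence of $\cD$ that takes $A$ to $X$.

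\begin{lemma}\label{lem:lift}
For each $\alpha\in G(Q)$ there is an autoequivalence $\tilde\alpha$ of $\cD$ with $\pi\tilde\alpha A\cong T^\alpha$.
\end{lemma}

\begin{proof}
A mutation sequence for $\alpha$ yields a nondegenerate potential $W'$ on $Q$, homogeneous of degree $1$ for some grading $w'$, and an object $X=\bigoplus X_b$ with $\pi X=T^\alpha$. A nondegenerate potential contains every chordless oriented cycle with nonzero coefficient \cite{GLS}. So each face has degree $1$ for $w'$, and by Lemma \ref{lem:contr}, $w'-w$ is a coboundary. Replacing the $X_b$ by suitable $\Theta^{k_b}X_b$, we may assume that $w'=w$. By Lemma \ref{lem:faces}, $W'$ is now a linear combination of the faces with nonzero coefficients. Rescaling the arrows turns it into $W$, and the recognition theorem applies.
\end{proof}

\begin{lemma}\label{lem:curves}
For every autoequivalence $\tilde\alpha$ of $\cD$, the objects $C_b=\rho\tilde\alpha E_b$ are graded simple closed curves with local systems of rank one. These curves fill $\Sigma$. The intersection numbers $i(C_b,C_{b'})$ and $i(C_b,\phi C_{b'})$ are bounded independently of $\tilde\alpha$.
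\end{lemma}

\begin{proof}
Put $Y_b=\tilde\alpha E_b$. By \eqref{eq:les} and Serre duality, the graded endomorphism space of $C_b$ has one generator in degree $0$, one in degree $1$, and no others. In particular, $C_b$ is indecomposable. By \cite{HKK}, an indecomposable object of $\cF$ is an immersed arc or a primitive closed curve, with an indecomposable local system. Arcs have infinite dimensional endomorphism spaces. For a closed curve with $s$ essential double points and a local system of rank $r$, the dimension is $2r+2sr^2$. Hence $r=1$ and $s=0$.

For $b<b'$ we have $\Hom^*(Y_{b'},Y_b)=0$. So \eqref{eq:les} gives $\Hom^*(C_b,C_{b'})\cong\Hom^*(E_b,E_{b'})$. Thus $C_b$ and $C_{b'}$ cross once if $b$ and $b'$ are adjacent in $Q$, and the intersection matrix of the $C_b$ is $B$ up to orientations. So they form a connected system that spans $H_1(\Sigma;\Q)$, and they fill by Lemma \ref{lem:fill}.

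Autoequivalences commute with the Serre functor. By Proposition \ref{pro:seidel}, for any $k$,
\[i(C_b,\phi^{-k}C_{b'})\le\dim\Hom^*(E_b,\Theta^kE_{b'})+\dim\Hom^*(E_b,\Theta^{k-1}E_{b'}),\]
and the right side does not depend on $\tilde\alpha$.
\end{proof}

Let $Z(\phi)$ be the centralizer of $\phi$ in the mapping class group $\Mod(\mathring\Sigma)$.

\begin{lemma}\label{lem:orbits}
The systems of curves $C=(C_1,\dots,C_m)$ that arise in Lemma \ref{lem:curves} lie in finitely many orbits of $Z(\phi)$.
\end{lemma}

\begin{proof}
The $2m$ curves of $(C,\phi C)$ have bounded pairwise intersection numbers. So these pairs lie in finitely many orbits of $\Mod(\mathring\Sigma)$. Fix one pair $(C^0,\phi C^0)$, and suppose that $(C,\phi C)=(\psi C^0,\psi\phi C^0)$. Then $\phi^{-1}\psi^{-1}\phi\psi$ fixes each curve of the filling system $C^0$, so it belongs to a fixed finite group. Thus $\psi^{-1}\phi\psi$ takes finitely many values, and $\psi$ lies in one of finitely many cosets $Z(\phi)\psi_j$.
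\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:index}]
The group $\langle\phi\rangle$ has finite index in $Z(\phi)$. For pseudo-Anosov $\phi$ this is a theorem of McCarthy, see \cite{Iv}. For a torus knot, $Z(\phi)/\langle\phi\rangle$ embeds in the mapping class group of the quotient orbifold \cite{MH}. This orbifold is a sphere with two cone points and one puncture, so that group is finite.

Let $\alpha\in G(Q)$, and let $\tilde\alpha$ be as in Lemma \ref{lem:lift}. Replacing $\tilde\alpha$ by $\Theta^k\tilde\alpha$ does not change $T^\alpha$, and it replaces $C$ by $\phi^{-k}C$. By Lemma \ref{lem:orbits}, we may therefore assume that the underlying curves of $C$ belong to a finite list that does not depend on $\alpha$. Lemma \ref{lem:nil} now gives
\[\dim\Hom^*(E,\tilde\alpha E)\le\sum_{i=0}^{N-1}\sum_b\dim\Hom^*(V,\phi^iC_b),\]
and the right side is bounded independently of $\alpha$. As $A$ is an iterated extension of simple modules, the total dimension of the cohomology of $X=\tilde\alpha A$ is bounded, too.

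We claim that this cohomology occupies an interval of bounded length. Since $A$ has global dimension at most $2$, there are no nonzero morphisms between $\cD^{\le j}$ and $\cD^{\ge j+3}$ in either direction. If $H^*(X)$ vanished in degrees $j+1$ and $j+2$ but not on either side of them, then $X$ would split as the sum of its two truncations, with no morphisms between them. This is impossible, because $\End X\cong A$ is a connected algebra. Indeed, any two rows that are joined in $Q$ are joined by an arrow of weight $0$. The claim follows.

So for some $n$, the object $X[n]$ is an iterated extension of a bounded number of objects $E_b[j]$ with bounded $j$. Hence
\[\|\DT^n\alpha\|=1+\dim\Hom_\cC(T,\pi X[n+1])\]
is bounded independently of $\alpha$. By Lemma \ref{lem:deg}, there are only finitely many cosets $\langle\DT\rangle\alpha$. The statement about loops now follows from Theorem \ref{thm:gsw}.
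\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:grass}]
The mutable part of the quiver of $\Gr(k,n)$ is mutation equivalent to the quiver of $\beta=(\sigma_1\cdots\sigma_{k-1})^{n-k}$ \cite{SW}. The closure of $\beta$ is a torus knot. By Theorem \ref{thm:index}, $\langle\DT\rangle$ has finite index in $G(Q)$, and by the proof of Theorem \ref{thm:tri}(a), it is finite.
\end{proof}

\end{document}
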